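\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Sh}{\mathcal{S}}
\newcommand{\W}{\mathbb{W}}

\begin{document}

\title{Random surface growth and Tracy--Widom fluctuations of the Toom interface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An isolated step of the Borodin--Kuan growing surface moves as the Toom interface, a one-dimensional growth model with nonconvex flux and no known exact solution.

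We prove that at every slope except the inflection point of the flux, its height function converges to the KPZ fixed point, for both stationary and bounded deterministic data. In particular, the biased anchored interface has GOE Tracy--Widom fluctuations of order $L^{1/3}$. The exponent was predicted by Derrida, Lebowitz, Speer and Spohn, and the law by Barkema, Ferrari, Lebowitz and Spohn.

The proof traps the interface, in the convex order, between the KPZ equation and a Schur process carried by the two-dimensional dynamics.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns a random interface that arises in two different parts of statistical mechanics. Both descriptions take part in the proof.

\smallskip
\noindent\textbf{Spin exchanges.} Put spins $\sigma_x=\pm1$ on the sites $x=1,2,\dots$ and fix $a,b>0$. Each minus at rate $a$, and each plus at rate $b$, trades places with the nearest opposite spin on its right. The first $L$ spins form a Markov chain. We run it in its stationary state and set
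\[
M_L(t)=\sigma_1(t)+\dots+\sigma_L(t).
\]
This is the \emph{anchored Toom interface}. Derrida, Lebowitz, Speer and Spohn \cite{DLSS} obtained it as the low-noise limit of a phase boundary in Toom's cellular automaton. They predicted that $M_L$ fluctuates with exponent $1/3$ if $a\ne b$ and $1/4$ if $a=b$. A logarithmic correction is expected in the second case \cite{DS,PBMH}. Barkema, Ferrari, Lebowitz and Spohn \cite{BFLS} conjectured, and checked numerically, that for $a\neq b$ the limit is the Airy$_1$ process. See \cite{CrK} for rigorous results on invariant measures and couplings.

The model has no known exact solution. It is not a last passage model either, since its speed of growth is neither a convex nor a concave function of the slope.

\smallskip
\noindent\textbf{Random surface growth.} In the dynamics that Borodin and Kuan \cite{BK} attached to the Plancherel measures for $O(\infty)$, interlacing particles jump left and right, and lower particles block and push higher ones. The vacant positions form nonintersecting paths, which are the steps of a surface. A jump shifts a straight stretch of one path up to its next corner. In other words, it exchanges an increment of that path with the next opposite increment. Away from the wall, the surface is therefore a stack of Toom interfaces with $a=b=\frac12$ in which colliding moves are suppressed.

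Determinantal formulas describe such surfaces in great detail at a fixed time and along space-like paths \cite{BF,BK,Ku,CK}. They do not describe the evolution along a characteristic, which is what governs the fluctuations of a free step. We show that they nevertheless give a sharp one-sided bound for it.

\smallskip
\noindent\textbf{Results.} We prove the conjecture of \cite{BFLS} in Theorem \ref{anchored}. Let $a\ne b$ and
\begin{equation}\label{const}
\rho=\frac{\sqrt a}{\sqrt a+\sqrt b},\qquad s_L=\bigl(\rho(1-\rho)(1-2\rho)L\bigr)^{1/3},
\end{equation}
with the real cube root. Then, in finite-dimensional distributions in $\tau$,
\begin{equation}\label{main}
\frac{M_L\bigl(\tau s_L^2/\sqrt{ab}\bigr)-(2\rho-1)L}{s_L}\Longrightarrow 2\A_1(\tau),\qquad L\to\infty.
\end{equation}
Here $\A_1$ is the Airy$_1$ process, so the one-point limit is the GOE Tracy--Widom distribution.

This is a special case of convergence to the KPZ fixed point. We prove that convergence for all $a,b>0$ and all slopes except the inflection point of the speed. Theorem \ref{stationary} treats stationary data, and Theorem \ref{general} treats deterministic data that are bounded after scaling. Both concern the joint law at many points after one unit of KPZ time. No parameter of the model is scaled with $L$.

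For $a=b$ the anchored interface lies exactly at the inflection point. This is the direction of the wall in \cite{BK}, where the symmetric Pearcey kernel appears with exponent $1/4$. In this case we prove only an upper bound, of order $(L\log L)^{1/4}$.

The proof rests on two opposite inequalities. First, adding symmetric nearest-neighbor exchanges increases the fluctuations in the convex order. With enough of them the model becomes weakly asymmetric, so its fluctuations are at most those of the KPZ equation, and hence of the KPZ fixed point (Section \ref{upper}). Second, a free interface stays below the top path of a stack. For one family of observables, this shows that its fluctuations are at least those of the KPZ fixed point (Section \ref{lower}). Equality for that family then forces equality of the joint laws (Section \ref{limit}).

Proposition \ref{many} is the intertwining of \cite{BF,BK}, written for paths. The interpolation in Proposition \ref{convex} is of the kind used for correlation inequalities \cite{HP}. The weakly asymmetric limit follows \cite{GJ,GP}, and the bridge argument in Lemma \ref{maximum} follows \cite{CH}. Dirichlet forms were used in \cite{QV,QS} to compare finite-range exclusion processes with TASEP, all of which have a quadratic flux. Monotone couplings were used in \cite{ACH} to enlarge the class of initial data for ASEP. To our knowledge, the two-sided comparison in the convex order is new. The general results that we quote are collected in Appendix \ref{app}.

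\section{Stochastic Dynamics}

\subsection{Markov Chain for One Path}

A \emph{trajectory} is a right-continuous function $\R\to\Z$ with locally finitely many jumps, all of size $\pm1$. Give each level $x\ge1$ independent Poisson clocks $\uparrow$ and $\downarrow$ of rates $a$ and $b$. Given a boundary trajectory $h(0,\cdot)$, independent of the clocks, define $h(x,\cdot)$ recursively:
\begin{itemize}
\item if $\uparrow$ rings at $(x,t)$, then $h(x,t)=h(x-1,t)+1$;
\item if $\downarrow$ rings at $(x,t)$, then $h(x,t)=h(x-1,t)$;
\item otherwise $h(x,t)$ is the point of $\{h(x-1,t),h(x-1,t)+1\}$ nearest to $h(x,t-)$.
\end{itemize}
A ring erases the past of its level, so this defines $h$ for all $t\in\R$. Put $\eta_x=h(x)-h(x-1)\in\{0,1\}$. The spins $2\eta_x-1$ follow the exchange rule of the introduction. The anchored interface corresponds to $h(0,\cdot)\equiv0$, and then $M_L=2h(L,\cdot)-L$.

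\begin{lemma}\label{sturm}
Build $h$ and $h'$ from the same clocks, put $d_x=h(x,\cdot)-h'(x,\cdot)$, and let $\alpha\ge\beta$. If there are $t<t'$ with $d_L(t)>\alpha$ and $d_L(t')<\beta$, then such a pair of times also exists for $d_0$.
\end{lemma}
\begin{proof}
The three rules are monotone and commute with adding integers. Hence $d_x(t)>\alpha$ forces $d_{x-1}>\alpha$ somewhere on $(-\infty,t]$. Likewise, $d_x(t)\ge\beta>d_x(t')$ forces $d_{x-1}<\beta$ somewhere on $(t,t']$. Now use induction.
\end{proof}

\subsection{Markov Chain for Many Paths}

Let $\W$ be either $\Z$, or the set of strictly decreasing integer sequences $(H_i)$ with $H_i=-i$ for large $i$. The index will start from $0$ or from $1$. Each coordinate $H_i(x,t)$ gets its own clocks and follows the rules above, except that a ring is ignored if it would take $H(x,t)$ out of $\W$. Moves forced by the third rule never leave $\W$.

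Fix a rectangle $\{0,\dots,L\}\times[0,T]$, and let $\Gamma_x$ be the broken line
\[
(0,T)\to(x,T)\to(x,0)\to(L,0).
\]
The values of $H$ on $\Gamma_0$ and the clocks determine $H$ in the rectangle. Define a $\sigma$-finite measure $m_x$ on $\W$-valued configurations along $\Gamma_x$ as follows. Each step to the next level has weight $1$ if all increments are in $\{0,1\}$, and weight $0$ otherwise. On level $x$ there are finitely many unit jumps of single coordinates. An upward jump has weight $a\,dt$ and a downward jump has weight $b\,dt$.

\begin{proposition}\label{many}
The dynamics maps $m_{x-1}$ to $m_x$ if $\W=\Z$, and to $e^{-aT}m_x$ in the case of infinitely many paths.
\end{proposition}
\begin{proof}
Write $A=H(x-1,\cdot)$, $B=H(x,\cdot)$ and $\eta=B-A$. An upward event is a jump of $A_i$ alone, of $B_i$ alone, or of both together. Downward events are defined in the same way. The joint weight of $(A,B)$ is
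\begin{equation}\label{weight}
a^{\#\{\text{upward events}\}}\,b^{\#\{\text{downward events}\}}\exp\Bigl(-\int_0^TR\,dt\Bigr),
\end{equation}
where
\[
R=a\,\#\{i:\eta_i=0,\ B+e_i\in\W\}+b\,\#\{i:\eta_i=1,\ B-e_i\in\W\}.
\]

Now regard $B$ and $A(T)$ as given, and run $A$ backwards in time. Let $A_i$ decrease at rate $a$ if $\eta_i=0$, and increase at rate $b$ if $\eta_i=1$, provided that $A$ stays in $\W$. Let it be pushed by $B_i$ when this is needed to keep $\eta_i\in\{0,1\}$. Pushes again preserve $\W$. The weight of $B$ times the law of this chain is \eqref{weight} with $R$ replaced by
\[
R'=a\,\#\{i:\eta_i=0,\ A-e_i\in\W\}+b\,\#\{i:\eta_i=1,\ A+e_i\in\W\}.
\]

Split the indices into maximal blocks on which $\eta_i$ is constant and the $A_i$ are consecutive integers. The number of blocks is bounded along a given driving trajectory, so neither chain explodes. A block with $\eta=0$ contributes $a$ to $R$ through its highest element, and $a$ to $R'$ through its lowest. A block with $\eta=1$ contributes $b$ to $R$ through its lowest element, and $b$ to $R'$ through its highest. Thus $R=R'$ for one path. For infinitely many paths there is one infinite block, and $R=R'+a$. Integrating out $A$ on $[0,T)$ finishes the proof.
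\end{proof}

\subsection{The Stationary Interface}

For $0<\rho<1$ set
\[
r=\frac{\rho}{1-\rho},\qquad \chi=\rho(1-\rho),\qquad v=\frac ar-br,\qquad D=\frac ar+br.
\]
With primes denoting derivatives in $\rho$, direct computation gives
\begin{equation}\label{cgamma}
c:=-v'=\frac D\chi,\qquad v''=\frac{2a}{\rho^3}-\frac{2b}{(1-\rho)^3},\qquad
2\gamma:=\frac{\chi^3v''}{D}=\chi(1-2\rho)+\frac{\chi v}{D}.
\end{equation}

The \emph{stationary interface of density $\rho$} has $h(0,0)=0$ and a boundary trajectory that jumps up at rate $a/r$ and down at rate $br$. Take $\W=\Z$ in Proposition \ref{many} and multiply $m_x$ by $r^{h(L,0)-h(0,T)}$. The result is a constant, independent of $x$, times the product of two measures. One is the counting measure on vertical shifts. The other is a law with independent increments: Bernoulli$(\rho)$ in space, and the above random walk in time.

It follows that the unique stationary law of $(\eta_1,\dots,\eta_L)$ is the Bernoulli product, and that every $h(x,\cdot)$ has the increments of the same random walk. The increments of $h$ are thus invariant in law under shifts of $x$ and $t$, and we extend the stationary interface to $x\in\Z$.

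Put $\bar h(x,t)=h(x,t)-\rho x-vt$, rounding $x$ up when it is not an integer. For any boundary trajectory, define the scaled input and output
\begin{equation}\label{scaling}
\h_0(y)=\e\bar h\Bigl(0,\frac{2y}{D\e^2}\Bigr),\qquad
\h_1(y)=\e\bar h\Bigl(L,\frac Lc+\frac{2y}{D\e^2}\Bigr),\qquad \e=(\gamma L)^{-1/3}.
\end{equation}
The map $h\mapsto x-h$ exchanges $a$ with $b$ and $\rho$ with $1-\rho$. It changes the signs of $\bar h$, $\gamma$ and $\e$. So whenever $v''\neq0$ we may, and do, assume in the proofs that $v''>0$.

\subsection{An Inequality from the Auxiliary Paths}

Take paths indexed by $i\ge1$, and restrict $m_x$ to configurations with $H_i=-i$ for all $i$ at both corners $(0,T)$ and $(L,0)$. Write $H_i=\lambda_i-i$, so that $\lambda$ is a partition. Going along $\Gamma_x$, we start from $\varnothing$ and add $x$ vertical strips. We then add boxes with weight $b\,dt$ and remove them with weight $a\,dt$, reaching $\varnothing$ at $(x,0)$. This is a Schur process \cite{OR}, of finite total mass $Z_x$. For $x=0$ it is the multilayer PNG droplet of \cite{PS}.

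Let $\lambda^{(x)}$ have the normalized law and be independent of the stationary interface $h$. Fix a point $\mathsf p\in\Gamma_L$ and set
\[
X_x=h(\mathsf p)+\max_{\Gamma_x}\bigl(\lambda_1^{(x)}-h\bigr),\qquad x=0,L.
\]

\begin{corollary}\label{stack}
$\E(\alpha-X_0)_+\ge\E(\alpha-X_L)_+$ for every $\alpha\in\R$.
\end{corollary}
\begin{proof}
Add a path $H_0$ on top, with free endpoints and extra weight $r^{H_0(L,0)-H_0(0,T)}$. Up to a constant independent of $x$, the measure on $\Gamma_x$ becomes $Z_x\hat m_x$. Here $\hat m_x$ is obtained by taking $H_0=h+k$, with counting measure on $k\in\Z$, and restricting to the event that $H_0\ge\lambda_1^{(x)}$ on $\Gamma_x$.

Our modifications of $m_x$ involve only the two corners, so Proposition \ref{many} still applies. Without $H_0$ it gives $Z_0=e^{-aTL}Z_L$. With $H_0$ it then shows that the dynamics maps $\hat m_0$ to $\hat m_L$.

The top path obeys all of its $\uparrow$ rings and ignores some of its $\downarrow$ rings. Hence it dominates the free path $h+k$ that has the same clocks and the same values on $\Gamma_0$. Therefore
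\[
\sum_k\Prob\bigl(h+k\ge\lambda_1^{(0)}\text{ on }\Gamma_0,\ h(\mathsf p)+k<\alpha\bigr)\ \ge\ \hat m_L\bigl(H_0(\mathsf p)<\alpha\bigr).
\]
For integer $\alpha$ this is the claim. Both sides of the claim are linear between consecutive integers.
\end{proof}

\section{Comparison with the KPZ Equation}\label{upper}

Call a functional $f$ \emph{admissible} if it depends on finitely many values of its argument, is nondecreasing in each of them, and satisfies $f(u+k)=f(u)+k$ for constants $k$. Such an $f$ is $1$-Lipschitz in the supremum norm. Let $\B$ be a two-sided Brownian motion of variance $2$, and let $\K$ be an independent unit-time evolution of the KPZ fixed point; see Appendix \ref{app}.

\begin{theorem}\label{thmupper}
Let $\rho=\rho_L$ converge to a point of $(0,1)$ where $v''>0$. For the stationary interface, admissible $f,g$, and $\alpha\in\R$,
\[
\limsup_{L\to\infty}\E\bigl(\alpha-g(\h_1)+f(\h_0)\bigr)_+\le\E\bigl(\alpha-g(\K\B)+f(\B)\bigr)_+.
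\]
\end{theorem}

The proof occupies this section. Constants are uniform for $\rho$ in compact subsets of $(0,1)$.

\subsection{Stirring}

We work on a ring of $n$ sites. Let $\Omega_k$ be the set of $h:\Z\to\Z$ with increments in $\{0,1\}$ and $h(x+n)=h(x)+k$. The two Toom moves at $x$, of rates $a$ and $b$, are
\begin{equation}\label{moves}
h(z)\mapsto\max\{h(z),h(x-1)+1\},\qquad h(z)\mapsto\min\{h(z),h(x-1)+z-x\},
\end{equation}
for $z\ge x$. They are performed simultaneously at all points of $x+n\Z$. We add \emph{stirring}: every pair $\eta_x,\eta_{x+1}$ is exchanged at rate $\kappa\ge0$. Equivalently, at rate $\kappa$ each, $h(x)$ is reset to the largest or to the smallest value allowed by its neighbors. All these maps are monotone in $h$.

The Toom moves are $0^j1\to10^j$ and $1^j0\to01^j$. Their inverses are their mirror images, and each configuration admits as many inverse moves of either kind as direct ones. (For $k=0,n$ the moves are vertical shifts.) So the counting measure on $\Omega_k$ is invariant, and the adjoint chain is the image of the original one under $h(x)\mapsto-h(-x)$. In particular, the adjoint chain is monotone too. We start from Bernoulli$(\rho)$ increments. Then, modulo an additive constant,
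\begin{equation}\label{reversal}
h(x,t)\overset{d}{=}-h(-x,-t).
\end{equation}

\begin{proposition}\label{convex}
For admissible $f,g$, put $Y=g(h(\cdot,t))-f(h(\cdot,0))$. Then $\E Y$ does not depend on $\kappa$, and $\E(\alpha-Y)_+$ is nondecreasing in $\kappa$ for every $\alpha$. Thus $Y$ increases with $\kappa$ in the convex order.
\end{proposition}
\begin{proof}
The first claim holds because the increments are stationary and stirring has mean drift zero. For the second, condition on $k$. Let $P^\kappa_t$ be the semigroup, and let $\langle\cdot,\cdot\rangle$ be the pairing given by the counting measure. Put $F=\mathbf 1\{f\ge\beta\}$ and $G=\mathbf 1\{g<\beta+\alpha\}$. Summing over vertical shifts gives
\[
\int_0^1\langle F,P^\kappa_tG\rangle\,d\beta=\binom nk\,\E\bigl[(\alpha-Y)_+\mid k\bigr].
\]
Let $\kappa<\kappa'$. The function $F_s=(P_s^{\kappa'})^*F$ is nondecreasing, and $G_s=P^\kappa_{t-s}G$ is nonincreasing. Since the rates are bounded, they decay superexponentially as $h(0)\to-\infty$ and $h(0)\to+\infty$, respectively. We may therefore differentiate:
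\[
\frac d{ds}\langle F_s,G_s\rangle=-(\kappa'-\kappa)\sum_{h<h'}\bigl(F_s(h')-F_s(h)\bigr)\bigl(G_s(h')-G_s(h)\bigr)\ge0.
\]
The sum runs over pairs related by one stirring move. Integration over $[0,t]$ yields $\langle F,P_t^\kappa G\rangle\le\langle F,P_t^{\kappa'}G\rangle$.
\end{proof}

For $\kappa=0$ the ring process converges locally, as $n\to\infty$, to the stationary interface. To see this, use the same initial spins and clocks on $[-n/3,n/3]$. By stationarity, with probability tending to one, neither process has a run of $\log^2n$ equal spins there before a fixed time. Discrepancies enter only from the left. Their front advances by $O(\log^2n)$ at rate $O(\log^2n)$, so it does not reach a fixed window.

From now on $n$ is taken sufficiently large in terms of all other parameters, and errors exponentially small in $n$ are omitted.

\subsection{Preliminary Estimates}

Write $\bar\eta=\eta-\rho$, and let $\tau_x$ be the shift. The Toom moves give $h(x)$ the drift $\tau_xJ$, where
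\[
J=\sum_{j\ge1}J_j,\qquad J_j=a\prod_{i=0}^{j-1}(1-\eta_{-i})-b\prod_{i=0}^{j-1}\eta_{-i},\qquad \E J=v.
\]
For a smooth compactly supported $\phi$, put $\phi_x(t)=\int_{x-1}^x\phi(y-ct)\,dy$ and $U_t=\sum_x\phi_x(t)\bar h(x,t)$. Summation by parts and $v'=-c$ give
\begin{equation}\label{dynkin}
U_t-U_0=\mathcal M_t+N_t+\int_0^t\sum_x\Bigl[\kappa(\phi_{x-1}-\phi_x)+c\bigl(\phi(x-1-cs)-\phi_x\bigr)\Bigr]\bar\eta_x\,ds,
\end{equation}
where $\mathcal M$ is a martingale and
\[
N_t=\int_0^t\sum_x\phi_x\,\tau_x(J-v-v'\bar\eta_0)\,ds.
\]
Let $\|\cdot\|$ denote $L^2$ norms. The stirring part of $\mathcal M$ has bracket $\kappa\int_0^t\sum_x\phi_x^2(\eta_x-\eta_{x+1})^2ds$. The Toom part has variance at most $Ct\|\phi\|^2$, because runs have geometric tails. The integral in \eqref{dynkin} has second moment at most $C(\kappa+1)^2t^2\|\phi'\|^2$.

The next lemma is the second-order Boltzmann--Gibbs principle of \cite{GJ} for this model. Put $q_\ell=\bigl(\ell^{-1}\sum_{i=0}^{\ell-1}\bar\eta_{-i}\bigr)^2-\chi/\ell$.

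\begin{lemma}\label{BG}
For $\ell\ge2$ and $\kappa>0$,
\begin{equation}\label{BG1}
\E\Bigl(N_t-\frac{v''}2\int_0^t\sum_x\phi_x\tau_xq_\ell\,ds\Bigr)^2\le Ct\|\phi\|^2\Bigl(\frac{|v''|^2\ell+\log^2\ell}{\kappa}+\frac t{\ell^2}\Bigr).
\end{equation}
The same bound, with $|v''|^2t/\ell$ added inside the last bracket, holds for $\E N_t^2$.
\end{lemma}
\begin{proof}
Let $V$ be a centered function of $\ell$ consecutive spins. Independence gives
\begin{equation}\label{static}
\Bigl\|\sum_x\phi_x\tau_xV\Bigr\|^2\le2\ell\|V\|^2\|\phi\|^2.
\end{equation}
Suppose that $V$ is also centered conditionally on the sum of these spins. Let $\mathcal D$ be the Dirichlet form of stirring at rate one. Apply the spectral gap in each translate of the interval, and then Cauchy--Schwarz. For any function $\Psi$ of the spins, this gives
\[
\E\Bigl[\Psi\sum_x\phi_x\tau_xV\Bigr]\le C\ell^{3/2}\|V\|\,\|\phi\|\,\mathcal D(\Psi)^{1/2}.
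\]
The full Dirichlet form is at least $\kappa\mathcal D$. Hence, by (A5),
\begin{equation}\label{KV}
\Bigl\|\int_0^t\sum_x\phi_x\tau_xV\,ds\Bigr\|\le C(t/\kappa)^{1/2}\ell^{3/2}\|V\|\,\|\phi\|.
\end{equation}

Let $g_j=J_j-\E J_j-(\E J_j)'\bar\eta_0$. Its norm decays exponentially in $j$, and $g_1=0$. Let $\E_\ell$ denote conditional expectation given $\sum_{0\le i<\ell}\eta_{-i}$. It sends a product of $k$ distinct $\bar\eta$'s from this interval to the average $e_k$ of all such products. The $e_k$ are orthogonal, and $\|e_k\|^2=\chi^k/\binom\ell k$. For $j\le\ell$,
\[
\E_\ell\prod_{i<j}\eta_{-i}=\sum_k\binom jk\rho^{j-k}e_k.
\]
Since $\binom jk/\binom\ell k\le(j/\ell)^k$ and $\rho^2+\chi=\rho$, the terms with $k\ge3$ have total squared norm at most $(j/\ell)^3\rho^j$. Products of the $1-\eta_{-i}$ are treated in the same way. Also $q_\ell=(1-1/\ell)e_2+(1-2\rho)e_1/\ell$. Therefore $V_\ell=\E_\ell\sum_{j\le\ell}g_j$ satisfies
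\[
\|V_\ell-\tfrac12v''q_\ell\|\le C\ell^{-3/2},\qquad \|q_\ell\|\le C/\ell.
\]

Let $\ell_i=\lceil\ell2^{-i}\rceil$, stopped when it reaches $1$. Then
\[
J-v-v'\bar\eta_0-\tfrac12v''q_\ell=\sum_i\Bigl(V_{\ell_{i+1}}+\sum_{\ell_{i+1}<j\le\ell_i}g_j-V_{\ell_i}\Bigr)+\bigl(V_\ell-\tfrac12v''q_\ell\bigr)+\sum_{j>\ell}g_j.
\]
The $i$th term of the first sum is annihilated by $\E_{\ell_i}$ and has norm at most $C(|v''|\ell_i^{-1}+\ell_i^{-3/2})$. Apply \eqref{KV} to these terms and \eqref{static} to each of the others. This gives \eqref{BG1}. The last claim follows from \eqref{static} with $V=q_\ell$.
\end{proof}

\begin{corollary}\label{variance}
For the stationary interface without stirring and $t\ge2$,
\[
\E\,\bar h(ct,t)^2\le C\bigl((|v''|t)^{2/3}+\sqrt{t\log t}\bigr).
\]
\end{corollary}
\begin{proof}
Let $\ell$ be the expression in brackets, rounded up. By Proposition \ref{convex} and Fatou's lemma, we may pass to a large ring and add stirring at rate $\kappa=\ell^2/t\ge\log t$. Let $\phi$ be a fixed smooth probability density dilated by $\ell$, so that $\|\phi\|^2\le C/\ell$ and $\|\phi'\|^2\le C/\ell^3$. By the bounds above, each term on the right of \eqref{dynkin} has second moment $O(\ell)$. So do $U_0$ and $U_t-\bar h(ct,t)$, since the increments in space are independent.
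\end{proof}

\subsection{The Weakly Asymmetric Limit}

Fix $\nu>0$, take $\kappa=2v''\nu/\e$, and set
\[
\mathsf H_s(y)=\e\bar h\Bigl(sL+\frac{2y}{\chi\e^2},\frac{sL}c\Bigr).
\]
Note that $L/c=2/(\chi^2v''\e^3)$.

\begin{lemma}\label{weak}
As $L\to\infty$ and then $\nu\to0$, the pair $(\mathsf H_0,\mathsf H_1)$ converges to $(\B,\K\B)$ in finite-dimensional distributions, with bounded second moments.
\end{lemma}
\begin{proof}
For a test function $\psi$, take $\phi(x)=\frac12\chi\e^3\psi(\chi\e^2x/2)$. In scaled time, \eqref{dynkin} reads
\[
\mathsf H_s(\psi)-\mathsf H_0(\psi)=\mathcal M_s+N_s+\nu\int_0^s\mathsf H_{s'}(\psi'')\,ds'+o(1),
\]
where the error tends to zero in $L^2$, uniformly on bounded time intervals. The Toom part of $\mathcal M$ has variance $O(\e)$. The stirring part has vanishing jumps, and its bracket tends to $4\nu s\|\psi\|^2$ in $L^2$. So $\mathcal M$ converges to a Brownian motion.

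Apply Lemma \ref{BG} with $\ell\asymp\sqrt{\kappa t}$ if $\kappa t\ge1$, and use \eqref{static} otherwise. This gives
\[
\E(N_s-N_{s'})^2\le C_\nu|s-s'|^{3/2}\|\psi\|^2.
\]
Hence $N$ is tight, and its limits have zero quadratic variation. Next take $\ell=\lceil2\delta/(\chi\e^2)\rceil$ in \eqref{BG1}. It shows that $N_s$ differs from
\[
\frac14\int_0^s\!\!\int\psi(y)\Bigl[\Bigl(\frac{\mathsf H_{s'}(y)-\mathsf H_{s'}(y-\delta)}\delta\Bigr)^2-\frac2\delta\Bigr]dy\,ds'
\]
by a variable with second moment at most $C_\nu\delta s\|\psi\|^2+o(1)$. These bounds extend to Schwartz functions by approximation.

By Mitoma's criterion $\partial_y\mathsf H$ is tight. Every limit satisfies conditions (i)--(iii) of (A3), and \eqref{reversal} gives condition (iv). So $\partial_y\mathsf H$ converges to the derivative of the Cole--Hopf solution $\mathsf H^\nu$ of \eqref{KPZ} started from $\B$.

It remains to recover the additive constant at time $1$. Let $\psi_R$ be a fixed smooth probability density dilated by $R$. The bounds above give
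\[
\limsup_L\E\bigl(\mathsf H_1(\psi_R)-\mathsf H_0(\psi_R)\bigr)^2\le C_\nu/R.
\]
The field $\mathsf H^\nu_1-\mathsf H^\nu_0$ is integrable and is a shift-equivariant function of white noises. So its $\psi_R$-average tends to its mean as $R\to\infty$. Thus $(\mathsf H_0,\mathsf H_1)$ converges to $(\B,\mathsf H_1^\nu-\E\mathsf H_1^\nu(0))$. Independence of the spatial increments lets us pass from smooth averages to point values.

By Proposition \ref{convex}, the second moments for $\nu\le1$ are bounded by those for $\nu=1$. Hence the centerings converge in (A4). Since $\E\K\B(0)=0$, the limit as $\nu\to0$ is $(\B,\K\B)$.
\end{proof}

Lemma \ref{weak}, the symmetry \eqref{reversal}, and the reflection symmetry of $\K$ also give
\begin{equation}\label{FPrev}
(\B,\K\B)\overset d=(-\K\B,-\B)\quad\text{modulo a common additive constant.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thmupper}]
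By Proposition \ref{convex} and Lemma \ref{weak}, the asserted inequality holds for the pair $(\mathsf H_0,\mathsf H_1)$ built from the interface without stirring. For $i=0,1$, the space-time points that define $\h_i(y)$ and $\mathsf H_i(-y)$ are joined by a segment of velocity $c$ and duration $O(\e^{-2})$. By Corollary \ref{variance},
\[
\E\bigl(\h_i(y)-\mathsf H_i(-y)\bigr)^2=O(\e^{2/3}).
\]
The theorem follows by the reflection symmetry of $(\B,\K\B)$.
\end{proof}

\section{Asymptotics of the Auxiliary Paths}\label{lower}

Let $\PP_\theta(y)=\theta^{1/3}\A_2(\theta^{-2/3}y)-y^2/\theta$, where $\A_2$ is an Airy$_2$ process independent of everything else.

\begin{theorem}\label{thmlower}
In the setting of Theorem \ref{thmupper}, there is $\theta>0$ such that for all $p,\alpha\in\R$ and all finite nonempty $\Sigma\subset\R$,
\[
\liminf_{L\to\infty}\E\Bigl(\alpha-\h_1(p)-\max_\Sigma(\PP_\theta-\h_0)\Bigr)_+\ge\E\Bigl(\alpha-\K\B(p)-\sup_\R(\PP_\theta-\B)\Bigr)_+.
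\]
\end{theorem}

We deduce this from Corollary \ref{stack} with $T=\Lambda L$, where $\Lambda$ is a large constant. For $x=0,L$ put $t_x=(\chi x+brT)/D$. Then $t_L-t_0=L/c$, and both times lie in $(0,T)$. Define
\[
\xi_x(y)=\e\bigl(\lambda_1^{(x)}(x,t)-\rho x-vt-brT\bigr),\qquad t=t_x+\frac{2y}{D\e^2}.
\]
We move the time origin in \eqref{scaling} to $t_0$, and let $\mathsf p$ be the point on level $L$ that corresponds to $y=p$. Let $\theta$ be the limit of $ab\Lambda/(D\gamma)$.

\subsection{The Correlation Kernel}

\begin{lemma}\label{airy}
If $\Lambda$ is large, then $\xi_0\Rightarrow\PP_\theta$ and $\xi_L\Rightarrow\PP_{\theta+1}$ in finite-dimensional distributions.
\end{lemma}
\begin{proof}
Put $F_t(z)=(1+z)^x\exp(b(T-t)z-at/z)$. By \cite{OR}, the points $\lambda_i^{(x)}(x,t)-i$ form a determinantal process with kernel
\[
\frac1{(2\pi i)^2}\oint\!\!\oint\frac{F_t(z)}{F_{t'}(w)}\frac{w^{k'}}{z^{k+1}}\frac{dz\,dw}{z-w}
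-\frac{\mathbf 1_{t<t'}}{2\pi i}\oint e^{(t'-t)(bz+a/z)}z^{k'-k-1}dz
\]
at $(t,k;t',k')$. All contours go around $0$. The $w$-contour lies inside the $z$-contour and does not encircle $-1$.

Substitute $z=re^\zeta$ and $k=\rho x+vt+brT+u/\e$, and let
\[
\Theta(\zeta)=br(e^\zeta-1-\zeta)+\frac ar(e^{-\zeta}-1+\zeta).
\]
Up to a term independent of $\zeta$, which only conjugates the kernel, $\log F_t(z)-k\log z$ equals
\begin{equation}\label{action}
\frac{2abT}D(\sinh\zeta-\zeta)+x\Bigl[\log(1-\rho+\rho e^\zeta)-\rho\zeta-\frac\chi D\Theta(\zeta)\Bigr]-(t-t_x)\Theta(\zeta)-\frac{u\zeta}\e.
\end{equation}
By \eqref{cgamma}, the square bracket is $\gamma\zeta^3/3+O(\zeta^4)$. So for $\zeta=\e\omega$ the expression \eqref{action} converges to
\[
(\theta+x/L)\,\omega^3/3-y\omega^2-u\omega.
\]

For $z$ take the contour $\zeta=\min(|\varphi|,1)+i\varphi$, $|\varphi|\le\pi$. On it $\Re(\sinh\zeta-\zeta)\le-c_0|\zeta|^3$ for some $c_0>0$. For $w$ take $\zeta=-\min(|\varphi|,1)+i\varphi$ when $|\varphi|\le\pi/2$. After that, let $\Re\zeta$ decrease linearly to $-1-|\log r|$ at $\varphi=\pm\pi$. This contour leaves $-1$ outside, and on it $\Re(\sinh\zeta-\zeta)\ge c_0|\zeta|^3$.

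The real part of the square bracket is at most $C|\zeta|^3$ on the first contour and at least $-C|\zeta|^3$ on the second. For large $\Lambda$ it is therefore absorbed by the first term of \eqref{action}. The third term is $O(|\omega|^2)$. Shift the two contours by $+\e$ and $-\e$, respectively. Dominated convergence applies to the double integral, and the local central limit theorem applies to the single one. Thus the conjugated kernel times $\e^{-1}$ converges, locally uniformly in $u,u'$, to the extended Airy kernel in the coordinates of $\PP_{\theta+x/L}$.

On the shifted contours $\Re\omega\ge1$ and $\Re\omega\le-1$. So the scaled one-point density is at most $Ce^{-2u}$ for $u\ge0$. Hence the point processes converge together with their largest points.
\end{proof}

\subsection{The Maximum}

Put $\hat X_x=\e\bigl(X_x-\rho L-vt_{\mathsf p}-brT\bigr)$, where $t_{\mathsf p}$ is the time coordinate of $\mathsf p$.

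\begin{lemma}\label{maximum}
If $\Lambda$ is large, then $\hat X_L\Rightarrow\B(p)+\sup_\R(\PP_{\theta+1}-\B)$.
\end{lemma}
\begin{proof}
On the part of $\Gamma_L$ at time $T$ we have $\lambda_1\le L$, while $\rho x+vT+brT\ge aT/r\ge 2L$. The oscillation of $\bar h$ along $\Gamma_L$ is $O(\sqrt L)$ in probability. So this part does not contribute, and it remains to study $\h_1(p)+\sup(\xi_L-\h_1)$. Here $\h_1-\h_1(0)$ is a scaled random walk, independent of $\xi_L$, that converges to $\B$.

Condition on the other rows of $\lambda$ and on $\lambda_1$ outside a time interval. Inside the interval, $\lambda_1$ is then a random walk bridge conditioned to stay weakly above $\lambda_2$. Such a bridge dominates the free one. Indeed, free bridges with ordered endpoints can be coupled monotonically, since their jumps are $\pm1$. So the probability of staying above $\lambda_2$ increases with the current position. The conditioning therefore raises the upward rates and lowers the downward rates.

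We claim that for fixed $y_0<y_1$, $\mu\in\R$ and $K>0$, the event
\begin{equation}\label{chord}
\begin{gathered}
\xi_L(y)\ge\xi_L(y_0)+\mu(y-y_0)\ \text{ for some }y\ge y_1,\\
\xi_L(y_1)\le\xi_L(y_0)+\mu(y_1-y_0)-K
\end{gathered}
\end{equation}
has probability at most $e^{-K^2/(4(y_1-y_0))}+o(1)$. Decompose according to the last such $y$. This is a stopping time when the path is read backwards, given $\xi_L(y_0)$. Replace the path on $[y_0,y]$ by a free bridge whose right end is lowered onto the line, up to rounding. A bridge depends on its two rates only through their product, so we may tilt the walk to have the slope of the line. By the local central limit theorem, its deviation from the line at $y_1$ is asymptotically centered normal with variance at most $2(y_1-y_0)$, uniformly in $y$. This proves the claim.

Apply \eqref{chord} with $y_0=0$, $y_1=K=R$ and $\mu=-2$, and apply its mirror image. By Lemma \ref{airy}, with probability tending to one as $L\to\infty$ and then $R\to\infty$,
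\[
\xi_L(y)<\xi_L(0)-2|y|\quad\text{for all }|y|\ge R.
\]
By Doob's inequality, also $|\h_1(y)-\h_1(0)|\le|y|$ there. So the supremum may be restricted to $[-R,R]$.

Now take a grid of mesh $\delta$ covering this interval. Apply \eqref{chord} to consecutive grid points, with $\mu=\delta^{-2/3}$ and $K=\delta^{1/3}/2$. The limit process is locally H\"older of order greater than $1/3$. Hence, with probability tending to one as $L\to\infty$ and then $\delta\to0$,
\[
\sup_{[y_1,y_1+\delta]}\xi_L\le\xi_L(y_1-\delta)+2\delta^{1/3}
\]
for every grid point $y_1$. The supremum is thus approximated by the maximum over the grid, and Lemma \ref{airy} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmlower}]
Clearly $\hat X_0\ge\h_1(p)+\max_\Sigma(\xi_0-\h_0)$. At each time $\lambda^{(0)}$ is a Poissonized Plancherel partition, so $\xi_0(y)$ has bounded second moment \cite{BDJ}. Since $\xi_0$ is independent of $h$, Lemma \ref{airy} lets us replace it by $\PP_\theta$ in the expectation. By Corollary \ref{stack}, Lemma \ref{maximum} and Fatou's lemma, the $\liminf$ in the theorem is at least
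\[
\E\bigl(\alpha-\B(p)-\sup(\PP_{\theta+1}-\B)\bigr)_+.
\]
Finally, by \eqref{FPrev} and (A1),
\begin{align*}
\K\B(p)+\sup(\PP_\theta-\B)&\overset d=-\B(p)+\sup_{x,y}\bigl(\B(x)+\Sh(x,y)+\PP_\theta(y)\bigr)\\
&\overset d=-\B(p)+\sup(\B+\PP_{\theta+1}).
\end{align*}
It remains to replace $\B$ by $-\B$.
\end{proof}

\section{Asymptotics of the Interface}\label{limit}

\subsection{Stationary Data}

\begin{theorem}\label{stationary}
Let $a,b>0$, and let $\rho=\rho_L$ converge to a point of $(0,1)$ where $v''\ne0$. For the stationary interface, $(\h_0,\h_1)\Rightarrow(\B,\K\B)$ uniformly on compact sets.
\end{theorem}
\begin{proof}
The increments of $\h_0$ and of $\h_1$ converge to those of $\B$. By Corollary \ref{variance}, $\h_1(0)$ is centered and bounded in $L^2$. So the pair is tight. Denote a subsequential limit again by $(\h_0,\h_1)$. It satisfies the inequalities of Theorems \ref{thmupper} and \ref{thmlower}.

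Fix $p$. For a continuous $\xi$ with $\xi(y)/|y|\to-\infty$, put
\[
Y_\xi=\h_1(p)+\sup(\xi-\h_0),\qquad Y'_\xi=\K\B(p)+\sup(\xi-\B).
\]
The functional $u\mapsto\min_\Sigma(u-\xi)$ is admissible. Let $\Sigma$ increase to a dense set. By dominated convergence, Theorem \ref{thmupper} gives
\[
\E(\alpha-Y_\xi)_+\le\E(\alpha-Y'_\xi)_+\quad\text{for every }\xi.
\]
Theorem \ref{thmlower} gives the opposite inequality after averaging over $\xi=\PP_\theta$. Hence, for almost every $\xi$, equality holds at all rational $\alpha$. For such $\xi$ we have $Y_\xi\overset d=Y'_\xi$.

Fix $x\in\R$. By (A2), for each $j$ we can choose such a $\xi=\xi_j$ with a tall spike near $x$. Precisely, if $k_j$ is its maximum on $[x-1/j,x+1/j]$, then $\xi_j(y)\le k_j-j(1+|y|)$ outside this interval. It follows that $\sup(\xi_j-k_j-u)\to-u(x)$ for every continuous $u$ of at most linear growth. We conclude that
\begin{equation}\label{twopoint}
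\h_1(p)-\h_0(x)\overset d=\K\B(p)-\B(x)\qquad\text{for all }x,p.
\end{equation}

Now fix points $x_i,y_j$, and consider a linear combination
\[
Y=\sum_j\beta_j\h_1(y_j)-\sum_i\alpha_i\h_0(x_i),\qquad \sum_i\alpha_i=\sum_j\beta_j.
\]
Let $Y'$ be its counterpart for $(\B,\K\B)$. Both are centered. Their second moments are determined by those of the pairwise differences, so they are equal by \eqref{twopoint}. If all coefficients are positive, then after normalization Theorem \ref{thmupper} shows that the integrand in
\[
\int_\R\bigl[\E(\alpha-Y')_+-\E(\alpha-Y)_+\bigr]d\alpha=\tfrac12\bigl(\E Y'^2-\E Y^2\bigr)=0
\]
is nonnegative. So $Y\overset d=Y'$ on an open cone of coefficients.

By \eqref{twopoint} and (A1), all pairwise differences have exponential tails. The moments of $Y$ and $Y'$ are polynomials in the coefficients, so they agree for all coefficients, and they determine the laws. Since $\h_0(0)=0=\B(0)$, the two pairs have the same finite-dimensional distributions.
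\end{proof}

In particular, $\bar h(ct,t)/(\chi^2v''t/2)^{1/3}$ converges to the Baik--Rains distribution.

\subsection{Deterministic Data}

Fix $\rho$, and write $\Phi$ for the random map $\h_0\mapsto\h_1$ given by the clocks.

\begin{theorem}\label{general}
Let $a,b>0$ and $v''(\rho)\neq0$. Let $u_L$ be the scaled inputs of deterministic boundary trajectories. Suppose that $|u_L|\le K_0$ and that $u_L$ converges locally uniformly to a continuous function $u$. Then $\Phi u_L\Rightarrow\K u$ in finite-dimensional distributions.
\end{theorem}

We compare with stationary interfaces of nearby densities. For $|\mu|\le1$ define $\rho'$ by $v(\rho')-v(\rho)=D\mu\e/2$, so that $\rho'=\rho-\chi\mu\e/2+O(\e^2)$. Let $W^\mu$ be the stationary boundary trajectory of density $\rho'$, scaled as in \eqref{scaling} with the parameters of $\rho$. By Donsker's theorem and Doob's inequality, it converges to $\B^\mu(y)=\B(y)+\mu y$ in the norm $\sup|f(y)|/(1+|y|)$.

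The following lemma allows a general scale $\e$ in \eqref{scaling}, and it allows $v''=0$.

\begin{lemma}\label{apriori}
Let $\e=\e(L)>0$ satisfy $\e^3|v''|L+\e^4L\log L=O(1)$, and let $|u_L|\le K_0$. Then for large $L$ and all $K\ge\max(K_0,1)$,
\[
\sup_y\Prob\bigl(|\Phi u_L(y)|>3K\bigr)\le C/K^2.
\]
\end{lemma}
\begin{proof}
The mean of $\Phi W^\mu(y)-W^\mu(y)$ is
\[
\frac{\e L}c\bigl[v(\rho')-v-v'\cdot(\rho'-\rho)\bigr]=O(\e^3|v''|L+\e^4L).
\]
Moreover $|L/c(\rho')-L/c|=O(\e|v''|L+\e^2L)=O(\e^{-2})$. So Corollary \ref{variance}, at density $\rho'$, gives
\begin{equation}\label{L2}
\E\bigl(\Phi W^\mu(y)-W^\mu(y)\bigr)^2\le C.
\end{equation}

Take $W=W^{-1/K}$. Let $E$ be the event that $W(K^2)\ge10K$ and that there are no $y<y'$ with $W(y)<-K$ and $W(y')>K$. The process $K^{-1}W(K^2\,\cdot)$ converges to $\B^{-1}$ uniformly in $K\ge1$. Hence $\Prob(E)\ge c_1>0$, with $c_1$ independent of $K$.

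On $E$, apply Lemma \ref{sturm} to $u_L-W$ with $\alpha=2K$ and $\beta=-2K$. If $|\Phi W-W|\le K$ at $0$ and at $K^2$, it shows that
\[
\Phi u_L(0)>3K\quad\text{implies}\quad\Phi u_L(K^2)\ge7K.
\]
The event $E$ is independent of $\Phi u_L$, and the base point $0$ can be replaced by any other. Put $Q(K)=\sup_y\Prob(\Phi u_L(y)>3K)$. By \eqref{L2} and Chebyshev's inequality,
\[
Q(K)\le Q(2K)+C/(c_1K^2).
\]
For fixed $L$ we have $Q(K)=0$ for large $K$, because $0\le h(L,t)-h(0,t)\le L$. Iterating bounds the upper tail. For the lower tail, use $W^{1/K}$ and change all signs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Let $\h_1'$ be the output of the stationary interface of density $\rho'$ in its own scaling. Taylor expansion of $v$ and $c$ gives
\[
\Phi W^\mu(y)=(1+o(1))\,\h_1'\bigl(y+\mu/2+o(1)\bigr)+\mu y+\mu^2/4+o(1).
\]
By Theorem \ref{stationary} and the stationarity of $\Sh(x,y)+(x-y)^2$, we get
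\begin{equation}\label{tilted}
(W^\mu,\Phi W^\mu)\Rightarrow(\B^\mu,\K\B^\mu).
\end{equation}

Fix points $y_1,\dots,y_k$, a small $\delta$, and large $K,R$. Let $\psi$ be the continuous function that equals $0$ on $[-R,R]$ and $K$ on $[2R,4R]$, is linear in between, and has slope $-1$ on the two remaining rays. Put $R'=4R+K$. Let $W$ be $W^{-1}$ shifted so that $W(0)=u_L(0)$, and consider
\[
E=\bigl\{|W-u_L-\psi|(y)\le\delta+\tfrac12(|y|-R')_+\text{ for all }y\bigr\}.
\]
For all but countably many $\delta$, this converges to a continuity event of positive probability. On $E$ we have $u_L-W\le\delta$ to the left of $R'$, and $u_L-W\ge-\delta$ to the right of it. By Lemma \ref{sturm},
\begin{equation}\label{implication}
\Phi W(3R)>\Phi u_L(3R)+\delta\quad\text{implies}\quad\Phi u_L\le\Phi W+\delta\ \text{ on }(-\infty,3R).
\end{equation}

Conditioning on $E$ does not change the law of $\Phi u_L$. By \eqref{tilted}, it turns $\Phi W$ in the limit into $\K w$, where $w$ is independent of $\Sh$ and lies in the corresponding tube around $u+\psi$. Every such $w$ satisfies
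\[
|w(x)|\le K_0+K+\delta+2|x-y|\qquad\text{for }y\in[-R,4R].
\]
Take $y\in\{y_1,\dots,y_k,3R\}$. With probability tending to one as $R\to\infty$, the suprema defining $\K w(y)$ and $\K u(y)$ are attained in $|x-y|<R/2$. In that case
\[
|\K w(y_j)-\K u(y_j)|\le\delta,\qquad|\K w(3R)-\K u(3R)-K|\le\delta.
\]
The variables $\K u(3R)$ are tight uniformly in $R$, and so are $\Phi u_L(3R)$ by Lemma \ref{apriori}. So the premise of \eqref{implication} holds with conditional probability tending to one as $L,R,K\to\infty$ in this order. Letting $\delta\to0$, we obtain
\[
\liminf_L\Prob\bigl(\Phi u_L(y_j)\le\alpha_j\text{ for all }j\bigr)\ge\Prob\bigl(\K u(y_j)<\alpha_j\text{ for all }j\bigr).
\]

Repeat the argument with $W^{+1}$ and $-\psi$, applying Lemma \ref{sturm} to $W-u_L$. This gives $\Phi u_L\ge\Phi W-\delta$ with high conditional probability. It bounds the corresponding $\limsup$ by $\Prob(\K u(y_j)\le\alpha_j\text{ for all }j)$.
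\end{proof}

\subsection{The Anchored Interface}

\begin{theorem}\label{anchored}
If $a\ne b$, then \eqref{main} holds. If $a=b$, then for large $L$ and all $K\ge1$,
\[
\Prob\bigl(|M_L|>K(L\log L)^{1/4}\bigr)\le C/K^2.
\]
\end{theorem}
\begin{proof}
For the density \eqref{const} we have $v=0$, $D=2\sqrt{ab}$ and $2\gamma=\chi(1-2\rho)$. The anchored boundary is $u_L\equiv0$.

If $a\neq b$, then $\gamma\ne0$ and $\e=2^{1/3}/s_L$. After a shift of time, the left side of \eqref{main} is $2^{2/3}\h_1(2^{2/3}\tau)$. By Theorem \ref{general} and (A1), it converges to $2\A_1(\tau)$.

If $a=b$, then $v''=0$, and Lemma \ref{apriori} applies with $\e=(L\log L)^{-1/4}$.
\end{proof}

\appendix
\section{Generalities on the Limit Processes}\label{app}

\textbf{(A1) The KPZ fixed point} \cite{MQR,DOV,NQR}. Its evolution over unit time is
\[
\K u(y)=\sup_x\bigl(u(x)+\Sh(x,y)\bigr),
\]
where $\Sh$ is the Airy sheet. The law of $\Sh(x,y)+(x-y)^2$ is invariant under translations of $\R^2$, under exchange of $x$ and $y$, and under changing the signs of both. In either variable it is an Airy$_2$ process, which grows sublinearly. One has
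\[
\K\PP_\theta\overset d=\PP_{\theta+1},\qquad\K0\overset d=2^{1/3}\A_1(2^{-2/3}\,\cdot),
\]
and $2\A_1(0)$ has the GOE Tracy--Widom law. The process $\K\B-\K\B(0)$ has the law of $\B$. The variable $\K\B(0)$ has the Baik--Rains law \cite{BR}, which has mean zero and exponential tails.

\smallskip\noindent
\textbf{(A2) The Gibbs property} \cite{CH}. The process $\PP_\theta$ is the top curve of a line ensemble. Given the other curves and its own values outside an interval, it is a Brownian bridge of variance $2$ conditioned to stay above the second curve. In particular, it is locally H\"older of every order below $1/2$. Given its values outside an interval, it exceeds any prescribed level inside with positive probability.

\smallskip\noindent
\textbf{(A3) Energy solutions} \cite{GP}. Let $u_s$ be a continuous process with values in tempered distributions on $\R$. Assume that:
\begin{itemize}
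\item[(i)] each $u_s$ is a white noise of variance $2$;
\item[(ii)] for each test function $\psi$, the process
\[
u_s(\psi)-u_0(\psi)-\nu\int_0^su_{s'}(\psi'')\,ds'-\mathcal N_s(\psi)
\]
is a continuous martingale with bracket $4\nu s\|\psi'\|^2$, where $\mathcal N(\psi)$ has zero quadratic variation;
\item[(iii)] $\mathcal N_s(\psi)=-\frac14\lim_{\delta\to0}\int_0^s\int\psi'(y)\,u_{s'}(\delta^{-1}\mathbf 1_{[y-\delta,y]})^2\,dy\,ds'$;
\item[(iv)] on each bounded time interval, the time reversal of $u$ satisfies the same conditions with the opposite sign in (iii).
\end{itemize}
Then $u$ has the law of $\partial_y\mathsf H^\nu$, where $\mathsf H^\nu$ is the Cole--Hopf solution, started from $\B$, of
\begin{equation}\label{KPZ}
\partial_s\mathsf H=\nu\,\partial_y^2\mathsf H+\tfrac14(\partial_y\mathsf H)^2+2\sqrt\nu\,\dot{\mathcal W}.
\end{equation}
Here $\dot{\mathcal W}$ is a space-time white noise.

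\smallskip\noindent
\textbf{(A4) Large-time limit of the KPZ equation} (\cite{Wu}; see also \cite{QS,Vi}). Letting $\nu\to0$ in \eqref{KPZ} is the $1{:}2{:}3$ scaling. There are constants $C_\nu$ such that, for every continuous initial condition $u$ of at most linear growth, $\mathsf H_1^\nu+C_\nu\Rightarrow\K u$.

\smallskip\noindent
\textbf{(A5) Two inequalities for Markov chains.} For a stationary finite Markov chain with Dirichlet form $\mathcal E$, not necessarily reversible, the Kipnis--Varadhan inequality (see \cite{CLO}) states that
\[
\E\Bigl(\int_0^tV_s(\eta_s)\,ds\Bigr)^2\le C\int_0^t\sup_\Psi\bigl\{2\E[V_s\Psi]-\mathcal E(\Psi)\bigr\}\,ds,
\]
with an absolute constant $C$. Stirring on an interval of $\ell$ sites has spectral gap at least $1/(C\ell^2)$, for any number of particles \cite{Qu}.

\begin{thebibliography}{99}
\bibitem{ACH} A. Aggarwal, I. Corwin, M. Hegde, KPZ fixed point convergence of the ASEP and stochastic six-vertex models, arXiv:2412.18117.
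\bibitem{BDJ} J. Baik, P. Deift, K. Johansson, On the distribution of the length of the longest increasing subsequence of random permutations, J. Amer. Math. Soc. 12 (1999).
\bibitem{BR} J. Baik, E. Rains, Limiting distributions for a polynuclear growth model with external sources, J. Stat. Phys. 100 (2000).
\bibitem{BFLS} G. Barkema, P. Ferrari, J. Lebowitz, H. Spohn, Kardar--Parisi--Zhang universality class and the anchored Toom interface, Phys. Rev. E 90 (2014).
\bibitem{BF} A. Borodin, P. Ferrari, Anisotropic growth of random surfaces in $2+1$ dimensions, Comm. Math. Phys. 325 (2014).
\bibitem{BK} A. Borodin, J. Kuan, Random surface growth with a wall and Plancherel measures for $O(\infty)$, Comm. Pure Appl. Math. 63 (2010).
\bibitem{CK} M. Cerenzia, J. Kuan, Hard-edge asymptotics of the Jacobi growth process, arXiv:1608.06384.
\bibitem{CLO} C.-C. Chang, C. Landim, S. Olla, Equilibrium fluctuations of asymmetric simple exclusion processes in dimension $d\ge3$, Probab. Theory Related Fields 119 (2001).
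\bibitem{CH} I. Corwin, A. Hammond, Brownian Gibbs property for Airy line ensembles, Invent. Math. 195 (2014).
\bibitem{CrK} N. Crawford, G. Kozma, The Toom interface via coupling, J. Stat. Phys. 179 (2020).
\bibitem{DOV} D. Dauvergne, J. Ortmann, B. Vir\'ag, The directed landscape, Acta Math. 229 (2022).
\bibitem{DLSS} B. Derrida, J. Lebowitz, E. Speer, H. Spohn, Dynamics of an anchored Toom interface, J. Phys. A 24 (1991).
\bibitem{DS} P. Devillard, H. Spohn, Universality class of interface growth with reflection symmetry, J. Stat. Phys. 66 (1992).
\bibitem{GJ} P. Gon\c{c}alves, M. Jara, Nonlinear fluctuations of weakly asymmetric interacting particle systems, Arch. Ration. Mech. Anal. 212 (2014).
\bibitem{GP} M. Gubinelli, N. Perkowski, Energy solutions of KPZ are unique, J. Amer. Math. Soc. 31 (2018).
\bibitem{HP} I. Herbst, L. Pitt, Diffusion equation techniques in stochastic monotonicity and positive correlations, Probab. Theory Related Fields 87 (1991).
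\bibitem{Ku} J. Kuan, The Gaussian free field in interlacing particle systems, arXiv:1109.4444.
\bibitem{MQR} K. Matetski, J. Quastel, D. Remenik, The KPZ fixed point, Acta Math. 227 (2021).
\bibitem{NQR} M. Nica, J. Quastel, D. Remenik, One-sided reflected Brownian motions and the KPZ fixed point, Forum Math. Sigma 8 (2020).
\bibitem{OR} A. Okounkov, N. Reshetikhin, Correlation function of Schur process with application to local geometry of a random 3-dimensional Young diagram, J. Amer. Math. Soc. 16 (2003).
\bibitem{PBMH} M. Paczuski, M. Barma, S. Majumdar, T. Hwa, Fluctuations of a nonequilibrium interface, Phys. Rev. Lett. 69 (1992).
\bibitem{PS} M. Pr\"ahofer, H. Spohn, Scale invariance of the PNG droplet and the Airy process, J. Stat. Phys. 108 (2002).
\bibitem{Qu} J. Quastel, Diffusion of color in the simple exclusion process, Comm. Pure Appl. Math. 45 (1992).
\bibitem{QS} J. Quastel, S. Sarkar, Convergence of exclusion processes and the KPZ equation to the KPZ fixed point, J. Amer. Math. Soc. 36 (2023).
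\bibitem{QV} J. Quastel, B. Valk\'o, $t^{1/3}$ superdiffusivity of finite-range asymmetric exclusion processes on $\Z$, Comm. Math. Phys. 273 (2007).
\bibitem{Vi} B. Vir\'ag, The heat and the landscape I, arXiv:2008.07241.
\bibitem{Wu} X. Wu, The KPZ equation and the directed landscape, arXiv:2301.00547.
\end{thebibliography}

\end{document}
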